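\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb,amsmath}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Fr}{Fr}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{The Generalised Fermat Equation $x^2+y^{2n}=z^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve $x^2+y^{2n}=z^5$ in coprime integers for every $n\ge 2$: all solutions have $xy=0$. The proof combines a Frey curve over $\Q(\sqrt5)$ with a $2$-adic Chabauty argument on the modular curves $X(p)$ that is uniform in~$p$.
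\end{abstract}

\maketitle

\section{Introduction}

By the \emph{generalised Fermat equation} of signature $(p,q,r)$, where $p,q,r\ge2$ are integers, one means
\[ x^p+y^q=z^r. \]
We call a solution in integers \emph{primitive} when $\gcd(x,y,z)=1$ and \emph{trivial} when $xyz=0$. For $1/p+1/q+1/r<1$, each signature has finitely many primitive solutions~\cite{DG}, and the non-trivial ones are expected to come from the ten identities listed in~\cite{SS}.

Effective forms of Vojta's conjecture were announced in December 2026 by Alp\"oge and a collaborator, and by OpenAI~\cite{OAI}. They would leave only finitely many such identities over all signatures. The constants are far too large to say which ones: the height bound for plane curves of degree $d$ quoted in~\cite{As} contains the term $(15d)^{4\cdot10^{16}}$. We have not examined these works and do not use them.

All ten identities contain a square, so the signatures with an exponent $2$, which lie outside Beal's conjecture, are of special interest. For $(2,3,n)$ several exponents have been treated, among them $n=15$ by Siksek and Stoll~\cite{SS}; see also~\cite{FNS}. The infinite families that have been solved completely include $(n,n,2)$ \cite{DM,Po}, $(2,4,n)$ \cite{El,BEN}, $(2,6,n)$ \cite{BC}, and $(2,2n,m)$ for $m=9,10,15$ \cite{BCDY}.

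For $(2,2n,5)$, the absence of non-trivial primitive solutions is known for $n=2$, $3$, $5$ by \cite{Br}, \cite{BC}, \cite{Po} respectively. Chen~\cite{Chen} proved it for primes $n>17$ with $n\equiv1\bmod4$. Here we settle the whole family.

\begin{thm}\label{thm:main}
Let $n\ge2$. Every primitive integer solution of
\begin{equation}\label{eqn:main}
x^2+y^{2n}=z^5
\end{equation}
is one of $(\pm1,0,1)$ and $(0,\pm1,1)$.
\end{thm}

The difficulty comes from $(0,\pm1,1)$, whose Frey curves have complex multiplication. Chen uses $\Q$-curves, and his congruence condition places the mod $n$ image in the normaliser of a split Cartan subgroup, where a theorem of Ellenberg~\cite{El} applies. Ellenberg's theorem in the non-split case needs an imaginary quadratic field, whereas these $\Q$-curves are defined over $\Q(\sqrt5)$.

We use a different Frey curve over $\Q(\sqrt5)$, built from a factorisation of the kind used in~\cite{AS}. Inertia at $2$ acts on its torsion through a quaternion group. This lets us count the relevant Hilbert newforms by hand. It also forces our point on the modular curve into the $2$-adic residue disc of a CM point. We take a trace, as in \cite{Ka,Si}, and compare it with a Heegner divisor. Kolyvagin's method makes their logarithms proportional, and an expansion modulo $2$ shows that they are not. The idea of comparing the directions of $2$-adic logarithms modulo $2$ appears in~\cite{PS}. Complex multiplication is essential to the argument, which therefore does not solve $x^2+y^3=z^p$.

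\section{Parametrisation of Solutions to $x^2+y^2=z^5$}

By the results just quoted, it is enough to take $n=p$ prime with
\begin{equation}\label{eqn:p}
p\in\{13,17\}\qquad\text{or}\qquad p\ge7,\quad p\equiv3\bmod4.
\end{equation}
Suppose that $(x,y,z)$ is a non-trivial primitive solution of~\eqref{eqn:main}. Factoring in $\Z[i]$ gives $x+iy^p=(u+iv)^5$, where $u$ and $v$ are non-zero, coprime and of opposite parity. Hence
\begin{equation}\label{eqn:uv}
y^p=vH,\qquad H=v^4-10u^2v^2+5u^4=5(u^2-v^2)^2-4v^4.
\end{equation}
If $5\nmid v$, then $v$ and $H$ are $p$th powers. If $5\mid v$, then $5v$ and $H/5$ are $p$th powers. There are five possibilities, and we give a section to each.
\begin{itemize}
\item Case 1: $v$ is even.
\item Case 2: $u$ is even and $5\mid v$.
\item Case 3: $u\equiv2\bmod4$ and $5\nmid v$.
\item Case 4: $4\mid u$, $5\nmid v$ and $p\ge11$.
\item Case 5: $4\mid u$, $5\nmid v$ and $p=7$.
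\end{itemize}
Unless stated otherwise, newforms have (parallel) weight $2$ and trivial character. We quote a few facts about classical newforms of level at most $289$ from the standard tables~\cite{LMFDB}; no other machine computation is needed. We write $\ord$ for the $2$-adic valuation with $\ord(2)=1$, and $O(c)$ for a term whose valuation is at least $\ord(c)$. Finally, $\omega$ is a primitive cube root of unity.

\section{Case 1}

Let $v$ be even. If $5\nmid v$, write $H=a^p$ and $v=b^p$. Then \eqref{eqn:uv} becomes
\[ a^p+2^{p+2}(b^4/2)^p=5(u^2-v^2)^2. \]
By \cite[Theorem 1.2]{BS}, the equation $X^p+2^\alpha Y^p=5Z^2$ with $p\ge7$ and $\alpha\ge6$ has no solution in non-zero pairwise coprime integers with $XY\ne\pm1$. So this is impossible.

Now let $5\mid v$, and for the moment allow $v$ to have either parity. With $H=5a^p$ and $v=5^{p-1}b^p$ we get
\[ a^p+4\cdot5^{p-5}(125b^4)^p=(u^2-v^2)^2. \]
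By \cite[Sections 2 and 3]{BS}, for a suitable sign the mod $p$ representation of
\[ F\colon Y^2=X^3\pm(u^2-v^2)X^2+\tfrac15v^4X \]
arises from a newform of level $10$ if $v$ is even, and of level $20$ or $40$ if $v$ is odd. There is no newform of level $10$, which disposes of Case~1.

We record one more consequence for later use. The newforms of levels $20$ and $40$ have $a_{11}=0$ and $4$. If $11\mid v$ and $p=7$, then $F$ has multiplicative reduction at $11$, and $a_{11}\equiv\pm12\bmod 7$. This holds for neither form.

\begin{prop}\label{prop:1}
The integer $v$ is odd. If $p=7$, then $55\nmid v$.
\end{prop}

\section{Case 2}

In the remaining cases $u$ is even, and they all use the same Frey curve. We introduce it here without any assumption on $v$ modulo~$5$. Put
\[ k=\Q(\sqrt5),\quad \eps=\tfrac12(1+\sqrt5),\quad d=5+2\sqrt5=\eps^3\sqrt5,\quad \fr=(\sqrt5). \]
Then $H$ is the norm of $v^2-du^2$. The curve $E_{a,b}\colon Y^2=X^3+2aX^2+bX$ has
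\[ c_4=16(4a^2-3b),\quad \Delta=64b^2(a^2-b),\quad j=\frac{64(4\lambda-3)^3}{\lambda-1}, \]
where $\lambda=a^2/b$. We take
\[ E=E_{du,\,dv^2}\ \text{ if }5\nmid v,\qquad E=E_{u,\,v^2/d}\ \text{ if }5\mid v. \]
In both cases $\lambda=du^2/v^2$.

Away from $10$, the element $v^2-du^2$ is coprime to its conjugate. So $E$ is semistable at every prime $\fq\nmid10$, and $p\mid\ord_\fq\Delta$. If $5\mid v$, then $E$ is multiplicative at $\fr$, with $\ord_\fr\Delta\equiv-10\not\equiv0\bmod p$. If $5\nmid v$, then $E$ is potentially good at $\fr$ and $\ord_\fr\Delta=3$. Inertia at $\fr$ then acts through $\psi\oplus\psi^{-1}$, where $\psi$ is a character of $\F_5^\times$ of order~$4$.

The completion of $k$ at $2$ is $k_2=\Q_2(\omega)$. We claim that
\begin{equation}\label{eqn:basis}
-1,\ \eps,\ \sqrt5,\ 2\quad\text{is a basis of }k_2^\times/k_2^{\times2}.
\end{equation}
Indeed, $-1$ and $\sqrt5$ have the form $1+2c$ with values of $c$ that span $\F_4$. Also $\sqrt{-d}$ generates the unramified quadratic extension of $k_2$, because $k(\sqrt{-d})=\Q(\zeta_5)$.

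Next we describe the action of $G_{k_2}$ on $E_{a,b}[3]$ when $b$ is a unit and $\lambda\equiv0$ or $4\bmod8$. In the variable $\xi=b/X$, the $3$-division polynomial is $\xi^4-6b\xi^2-8ab\xi-3b^2$. The squares of the sums of two of its roots are $4b(1-\omega^e\rho)$ for $e=0,1,2$, where $\rho=(1-\lambda)^{1/3}\equiv1+\lambda\bmod8$. Up to squares, the product of the last two is $1+\rho+\rho^2\equiv3+\lambda \bmod 8$, which is in the class of $-1$. If $\lambda\equiv4\bmod 8$, then $(1-\omega\rho)/(1-\omega)\equiv1+4\omega^2\bmod8$, which is in the class of $-d$. So the splitting field is
\[ L_b\ \text{ if }\lambda\equiv0\bmod8,\qquad L_{bd}\ \text{ if }\lambda\equiv4\bmod8, \]
where $L_c=k_2\bigl(i,\sqrt{c(1-\omega)}\bigr)$. The fields $L_1$ and $L_d$ are distinct totally ramified biquadratic extensions of $k_2$. For $E$ the splitting field is
\begin{equation}\label{eqn:L}
L=L_d\ \text{ if }4\mid u,\qquad L=L_1\ \text{ if }u\equiv2\bmod4.
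\end{equation}
Thus inertia acts on the Tate modules of $E$ at odd primes through the quaternion group. The projective image of $G_{k_2}$ normalises a Klein four-group, so it is finite of order dividing $24$. It is independent of the prime~\cite{ST}, and it is not changed by reduction modulo $3$ or modulo $p$. Hence $L$ is also the field cut out by the projective action on $E[p]$. In particular, $E[p]$ is absolutely irreducible.

The curve $E$ is modular~\cite{FLS}. By level lowering \cite[Theorem 7]{FS}, $E[p]$ arises from a Hilbert newform $f$ over $k$ that is unramified outside $10$. At $\fr$, it has conductor $\fr$ if $5\mid v$, and it is a principal series of inertial type $\psi\oplus\psi^{-1}$ if $5\nmid v$. By the argument just given, its projective representation at $2$ cuts out~$L$.

The curves $E_{0,-1}$ and $E_{2,-1}$ over $\Q$ have conductors $32$ and $160$, and their fields are $L_1$ and $L_d$. Let $\Pi_L$ be the representation of $\GL_2(k_2)$ attached to the one whose field is $L$. It has conductor exponent $5$, and the component of $f$ at $2$ is a quadratic twist of~it.

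Consider the newforms over $k$, unramified outside $10$, whose component at $2$ is $\Pi_L$ or its unramified quadratic twist. Let $\cS_0(L)$, $\cS_1(L)$, $\cS_2(L)$ consist of those which at $\fr$ are respectively unramified, of conductor $\fr$, and of type $\psi\oplus\psi^{-1}$.

\begin{lem}\label{lem:count}
We have $\#\cS_1(L)=4$ and $\#\cS_2(L)=8-2\,\#\cS_0(L)$.
\end{lem}

\begin{proof}
The representation $\Pi_L$ is compactly induced from a character of $\ell^\times U^2$. Here $\ell/k_2$ is a ramified quadratic extension, and $U^2$ is the second unit group of an Iwahori order \cite[\S\S15, 19]{BH}. Induce this character from $\mathcal O_\ell^\times U^2$ to $\GL_2(\Z_2[\omega])$. The result is a representation $\sigma$ of dimension $5\cdot3\cdot4=60$. It occurs once in each unramified twist of $\Pi_L$ and in no other irreducible representation~\cite{He}. Modulo scalars, $\mathcal O_\ell^\times U^2$ is a pro-$2$ group. So the character of $\sigma$ vanishes on elements of projective order $3$ or~$5$.

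A maximal order in the Hamilton quaternions over $k$ has class number one, and its unit group modulo the centre is $A_5$. Let $\tau$ be an irreducible representation of $\PGL_2(\F_5)$. By the Jacquet--Langlands correspondence, the total multiplicity of $\tau$ in the components at $\fr$ of our newforms is
\[ \dim(\sigma\otimes\tau)^{A_5}=\dim\tau+\tfrac14\operatorname{tr}\sigma(w)\operatorname{tr}\tau(w), \]
where $w\in A_5$ is an involution. Take for $\tau$ the trivial representation, the Steinberg representation, and the principal series of $(\psi,\psi^{-1})$. Their dimensions are $1,5,6$, and their traces at $w$ are $1,1,-2$. With $c=\frac14\operatorname{tr}\sigma(w)$ we obtain
\[ \#\cS_0=1+c,\qquad \#\cS_0+\#\cS_1=5+c,\qquad \#\cS_2=6-2c.\qedhere \]
\end{proof}

Let $\chi_c$ denote the character of $k(\sqrt c)/k$. The characters of $\Gal(L/k_2)$ fix $\Pi_L$, and $L(\sqrt{-d})$ contains the square root of every unit of $k_2$. So twisting gives actions of $\langle-1,\eps\rangle$ on $\cS_1(L)$ and of $\langle-1,\eps,\sqrt5\rangle$ on $\cS_2(L)$, these groups being taken modulo squares. By~\eqref{eqn:basis}, either $f$ or $f\otimes\chi_2$ lies in $\cS_1(L)\cup\cS_2(L)$.

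\medskip

Now suppose that $5\mid v$. The forms in $\cS_1(L)$ are Steinberg at $\fr$, so they have no self-twists. By Lemma~\ref{lem:count}, $\cS_1(L)$ is therefore a single orbit.

The group $\PGL_2(\Q_2)$ has exactly four irreducible representations of conductor exponent $5$~\cite{Tu}. They must be those of $E_{0,-1}$ and $E_{2,-1}$ and their unramified twists. So the base change of each classical newform of level $160$ lies in $\cS_1(L_1)\cup\cS_1(L_d)$. At level $160$ there are rational newforms with $a_{11}=\pm4$ and a conjugate pair with $a_{11}=\pm4\sqrt2$. Since $11$ splits in $k$, their base changes lie in different orbits, and so they account for both. Thus $f$ is a twist of one of these base changes by a quadratic character unramified at $11$.

If $11\nmid v$, then $E$ has good reduction at the two primes $\fq,\fq'$ above $11$, because $d$ reduces there to the non-residues $2$ and $8$. We conclude that
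\begin{equation}\label{eqn:11}
a_\fq(E)^2\equiv a_{\fq'}(E)^2\equiv16\ \text{ or }\ 32\pmod p.
\end{equation}
This also holds for $p=11$. In that case $a_{11}$ modulo $p$ is zero if the local representation is irreducible, and otherwise it is the eigenvalue of Frobenius on the unramified constituent \cite[Theorems 2.5 and 2.6]{Edi}. Counting points gives the following table.
\[
\begin{array}{c|cccccc}
u^2/v^2\bmod 11&0&1&3&4&5&9\\ \hline
a_\fq(E)^2&0&36&4&0&4&16\\
a_{\fq'}(E)^2&0&0&36&4&16&4
\end{array}
\]
No column satisfies~\eqref{eqn:11} for a prime $p\ge7$.

If $11\mid v$, then $E$ is multiplicative at $\fq$, and the same comparison gives $12^2\equiv16$ or $32\bmod p$. This forces $p=7$, contrary to Proposition~\ref{prop:1}.

\begin{prop}\label{prop:2}
The integer $v$ is not divisible by $5$.
\end{prop}

\section{Case 3}

From now on $u$ is even and $5\nmid v$, so $f$ or $f\otimes\chi_2$ lies in $\cS_2(L)$. The twisting group has order $8$, and we claim that it has no free orbit on this set. For $L=L_1$, the form of $E_{0,-1}$ lies in $\cS_0(L)$, so $\#\cS_2(L)<8$. For $L=L_d$, the set has at most $8$ elements. One of them is a twist of the form of $E_{0,d}$, which is fixed by $\chi_{-1}$. This proves the claim.

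So $f$ has a self-twist, and the corresponding quadratic extension must be totally imaginary. The candidates are $\chi_{-1}$ and $\chi_{-d}$. The second is unramified and non-trivial at $2$, so it does not fix $\Pi_L$. Hence $f$ is induced from a Hecke character $\Psi$ of $M=\Q(i,\sqrt5)$.

Let $\theta$ be the quotient of $\Psi$ by its conjugate under $\Gal(M/k)$. By our local descriptions, $\theta^2$ is unramified everywhere. The field $M$ has class number one. The infinity type of $\Psi$ is a CM type of $M$, so it is induced from $\Q(i)$ or from $\Q(\sqrt{-5})$. Writing $N$ for the norm to that subfield, we have
\[ \theta^2((\beta))=\bigl(N\beta/\overline{N\beta}\bigr)^{\pm2}. \]
If the subfield is $\Q(\sqrt{-5})$ and $(\beta)$ is a prime above $\fr$, then $N\beta=\pm\sqrt{-5}$ and this value is $1$. But over $k_\fr(d^{1/4})$ the curve $E$ has good reduction $Y^2=X^3+v^2X$. The squared ratio of its Frobenius eigenvalues is $(-7\pm24i)/25$, which is not $1$ modulo any prime above $p$. So the subfield is $\Q(i)$.

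Let $\theta_0$ be the corresponding quotient for $E_0=E_{0,-1}$ over $k$. After conjugating $\Psi$ if necessary, $\theta/\theta_0$ has order at most $2$. It is trivial on the id\`eles of $k$ and unramified outside $10$. It is therefore the restriction of $\chi_c$ for some $c\in\langle-1,\eps,\sqrt5,2\rangle$. This says that $f$ is a quadratic twist of the form of $E_{0,-c}$, so
\begin{equation}\label{eqn:cm}
E[p]\ \text{ is a quadratic twist of }\ E_{0,-c}[p].
\end{equation}

Suppose that $u\equiv2\bmod4$. By~\eqref{eqn:L}, both $\theta$ and $\theta_0$ cut out $L_1/k_2(i)$ locally at $2$. So $c$ is a square in $k_2(i)$, and \eqref{eqn:basis} gives $c=\pm1$ up to squares. Then $\theta=\theta_0$ is unramified above $\fr$. This is false, since inertia there acts through $\psi^2$.

\begin{prop}\label{prop:3}
We have $4\mid u$, and \eqref{eqn:cm} holds for some $c\in k^\times$.
\end{prop}

\section{Case 4}

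We begin by locating $E$ on the modular curve. This part applies to $p=7$ as well.

Let $X/\Q$ be the compactified moduli curve of elliptic curves with a basis of the $p$-torsion up to scalars, and let $J$ be its Jacobian. The curve $X$ has two geometric components, each a copy of $X(p)$. It has good reduction at $2$, and $G=\PGL_2(\F_p)$ acts on it over $\Q$. Its supersingular points in characteristic $2$ form one $G$-orbit, with stabilisers isomorphic to $A_4$. Fix an embedding $\overline\Q\subset\overline\Q_2$, and let $W$ be the ring of Witt vectors of~$\overline\F_2$.

Put $K=\Q(i)$, and let $Q_0\in X$ be a point given by $E_0$. The image $C$ of $(\Z[i]/p)^\times$ in $G$ is cyclic. The image $\vartheta$ of $i$ is its involution, and it fixes $Q_0$. An element $\tau\in G_K$ acts on the level structure of $Q_0$ by some $[\tau]\in C$. The curve $E_{0,-c}$ is a quartic twist of $E_0$. So by~\eqref{eqn:cm}, $E$ gives a point $Q\in X$ with
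\begin{equation}\label{eqn:gal}
\tau(Q+\vartheta Q)=[\tau](Q+\vartheta Q)\qquad\text{for }\tau\in G_M.
\end{equation}
Choose a Frobenius lift $\varphi\in G_{\Q_2(i)}$ and put $\iota=[\varphi]$. This is the image of a Gaussian integer of norm $2$, so $\iota^2=\vartheta$.

Inertia at $2$ acts on the level structures of $E$ and $E_{0,-c}$ through the same Klein four-group $V\ni\vartheta$. So $V$ fixes the reductions of $Q$ and $Q_0$, which are supersingular. The normaliser of $V$ in $G$ is $S_4$, so $V$ fixes exactly two supersingular points. They are interchanged by $\iota$, which normalises $V$ and has order $4$. Replacing $Q_0$ by $\iota Q_0$ if necessary, we may assume that $Q$ and $Q_0$ have the same reduction~$s$.

The residue disc of $s$ is the deformation space of the supersingular elliptic curve. The Hesse family therefore gives it a parameter $t$ over $W$ with
\[ j=\gamma^3,\qquad \gamma=\frac{t(t^3+216)}{t^3-27}. \]
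The stabiliser $A_4$ is generated by $t\mapsto\omega t$ and $t\mapsto3(t+6)/(t-3)$, and $V$ is the subgroup preserving $\gamma$. Modulo $2$, each element of $V$ has the form $t\mapsto t/(1+ct)$. We scale $t$ so that $\vartheta t=3(t+6)/(t-3)$. For $T=t+\vartheta t$ we have
\begin{equation}\label{eqn:T}
\begin{gathered}
t\cdot\vartheta t=3T+18,\\
\gamma-12=\frac{(t^2-6t-18)^2}{t^3-27}=\frac{(T-T_+)(T-T_-)}{T+3},
\end{gathered}
\end{equation}
where $T_\pm=6\pm6\sqrt3$. The fixed points of $\vartheta$ are $t=3\pm3\sqrt3$. Choose the sign of $\sqrt3$ so that $t(Q_0)=3+3\sqrt3$.

The map $\Theta=\iota^{-1}\varphi$ fixes $Q_0$, so it is a semilinear isometry of the disc. It commutes with $\vartheta$, so it fixes both fixed points of $\vartheta$. Since $j\circ\Theta=\varphi\circ j$ and $\gamma(Q_0)=12$, we have $\gamma\circ\Theta=\varphi\circ\gamma$. It follows that
\begin{equation}\label{eqn:Theta}
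\varphi^{-1}\circ t\circ\Theta\ \text{ is the image of $t$ under an element of }V.
\end{equation}

We have $\ord\lambda\ge4$, and the formula for $j$ gives
\[ \gamma(Q)=12\,\omega^e(1-4\lambda/3)(1-\lambda)^{-1/3} \]
for some $e$. By~\eqref{eqn:T}, $t(Q)=\omega^e(3\pm3\sqrt3)+O(4)$. Some element of inertia fixes $i$, hence $\sqrt3$, and acts on $Q$ as $\vartheta$. So $\vartheta t-t=-(t^2-6t-18)/(t-3)$ is $O(4)$ at $Q$. If $\omega^e\ne1$ it would have valuation $1$. Therefore
\begin{equation}\label{eqn:gamma}
\gamma(Q)=12(1-4\lambda/3)(1-\lambda)^{-1/3}=12\bigl(1-\lambda+O(\lambda^2)\bigr).
\end{equation}
The same holds for $Q'=\Theta Q$ with the conjugate $\lambda'$ of $\lambda$, since $2$ is inert in $k$. The points $Q$ and $Q'$ are close to the same fixed point of $\vartheta$. So \eqref{eqn:T} gives, with the same choice of sign throughout,
\begin{equation}\label{eqn:close}
\begin{split}
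T(Q)-T_\pm&=-3\lambda(2\pm\sqrt3)(1+O(4)),\\
T(Q')-T_\pm&=-3\lambda'(2\pm\sqrt3)(1+O(4)).
\end{split}
\end{equation}
Note that $\lambda+\lambda'=10u^2/v^2$ has valuation $\ord\lambda+1$, which is finite because $u\ne0$.

We need one more CM point. The curve $E_0/\langle(1,0)\rangle$ has $j=66^3$. With the level structure inherited from $Q_0$, it reduces to the Frobenius image $\iota s$ of $s$. Let $Q_1$ be its translate by $\iota^{-1}$. Then $Q_1$ lies in our disc, and $\tau Q_1=[\tau]Q_1$ for $\tau\in G_K$. As $\Theta$ fixes $Q_1$, we have $\gamma(Q_1)=66$, and so $T(Q_1)=33\pm21\sqrt3$. Put
\[ D=Q+\vartheta Q+Q'+\vartheta Q'-4Q_0,\qquad D'=Q_1+\vartheta Q_1-2Q_0. \]
By~\eqref{eqn:gal} and $G_K=G_M\cup\varphi G_M$,
\begin{equation}\label{eqn:DD}
\tau D=[\tau]D\quad\text{and}\quad\tau D'=[\tau]D'\qquad\text{for }\tau\in G_K.
\end{equation}

\medskip

Now assume that $p\ge11$. We shall integrate a differential that belongs to the following newform.

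\begin{lem}\label{lem:g}
For $p\ge11$ as in~\eqref{eqn:p}, there is a newform $g$ of level $p$ or $p^2$, without complex multiplication, such that $a_2(g)-1$ is a $2$-adic unit.
\end{lem}

\begin{proof}
For $p=11$, the form of level $11$ has $a_2=-2$. At levels $169$ and $289$ there are newforms whose $a_2$ is a root of $X^3+2X^2-X-1$ and of $X^3-3X+1$ respectively. These have no complex multiplication, as no imaginary quadratic field is ramified only at $13$ or only at~$17$.

Let $p\ge19$ with $p\equiv3\bmod4$. The group $U=\F_p^\times/\{\pm1\}$ has odd order. For a non-trivial character $\nu$ of $U$, twist the newforms of level $p$ and character $\nu^2$ by $\nu^{-1}$. The resulting forms have level $p^2$, trivial character, and inertial type $\nu\oplus\nu^{-1}$ at $p$. This type is not stable under the quadratic character modulo $p$, so they have no complex multiplication. By the Eichler--Selberg trace formula, the sum of their coefficients $a_2$ is an integer minus
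\[ \nu(2)+\nu(2)^{-1}+\nu(\beta)+\nu(\beta)^{-1}. \]
Here $\beta$ is the ratio of the roots of $X^2-X+2$, so that $\beta+\beta^{-1}=-3/2$. The last two terms are omitted if those roots are not in $\F_p$.

Suppose that all these coefficients reduce to $1$. Then every character of $U$ sends $[2]+[2^{-1}]+[\beta]+[\beta^{-1}]\in\F_2[U]$ to $0$ or $1$. This element is thus idempotent, so its support is stable under squaring. The support contains $2$, since $2\ne 2^{-1}$ in $U$ and $2+2^{-1}\ne\pm3/2$ in $\F_p$. Hence $4$ equals $2^{-1}$ or $\beta^{\pm1}$ in $U$. The first possibility gives $p\mid63$. The second gives $17/4=\pm3/2$, so $p=23$. But for $p=23$ the element $2$ has order $11$ in $U$, and $16$ is not in the support $\{2^{\pm1},4^{\pm1}\}$.
\end{proof}

Let $A_g$ be the abelian variety attached to $g$. We use the following form of Kolyvagin's theorem. It is a special case of \cite[Theorem 3.2]{Ne}, which extends \cite{BD,KL}.

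\begin{thm}\label{thm:kol}
Let $K'/K$ be a ring class field and $\chi$ a character of $\Gal(K'/K)$. Let $\mathcal M$ be the subspace of $A_g(K')\otimes\overline\Q$ on which the Hecke operators act as on $g$ and $\Gal(K'/K)$ acts by $\chi$. Suppose that some class in $J(K')$, supported on points with complex multiplication by $K$, has non-zero projection to $\mathcal M$ under some homomorphism $J\to A_g$ over $\Q$. Then $\dim\mathcal M=1$.
\end{thm}

Let $\mathcal O$ be the valuation ring of a finite extension of $W[1/2]$ containing the coefficients of $g$, and let $\fl$ be its maximal ideal. Let $\Lambda\subset H^0(X_{\mathcal O},\Omega^1)$ be the submodule on which the Hecke operators away from $p$ act as on $g$. It is non-zero, saturated and $G$-stable. Write $\eta\in\Lambda$ as $\sum_{n\ge1}c_n(\eta)t^{n-1}dt$. Put $\overline C=C/\langle\vartheta\rangle$ and $R=\mathcal O[\overline C]$. For $\eta\in\Lambda$, to be chosen below, define the $R$-valued differential
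\[ \Omega=\sum_{h}\,[h]\,h^*\eta=\sum_{n\ge1}c_nt^{n-1}dt, \]
where $h$ runs through representatives of $\overline C$. The integral of $\Omega$ over the divisor $(t)+(\vartheta t)-2(0)$ is
\[ I(T)=\sum_{n\ge1}c_n\frac{S_n}{n},\qquad S_n=t^n+(\vartheta t)^n\in\Z[T]. \]
All our values of $T$ lie in $W[\sqrt3]$; for $Q$ and $Q'$ this follows from~\eqref{eqn:gal}. Working in $R[1/2]\otimes_WW[\sqrt3]$, we may therefore write
\[ \int_D\Omega=A_0+A_1\sqrt3,\qquad\int_{D'}\Omega=B_0+B_1\sqrt3 \]
with $A_0,A_1,B_0,B_1\in R[1/2]$. We claim that
\begin{equation}\label{eqn:wedge}
A_0B_1=A_1B_0.
\end{equation}

It is enough to check this after applying a character $\chi$ of $\overline C$. Put $D_\chi=\sum_h\chi(h)hD$, and define $D'_\chi$ likewise. Let $r$ be an element of inertia with $r\sqrt3=-\sqrt3$. The integrals of $\eta$ over $D_\chi$ and $rD_\chi$ are $\chi(A_0)\pm\chi(A_1)\sqrt3$, and similarly for $D'_\chi$. So we must show that
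\begin{equation}\label{eqn:det}
\int_{D_\chi}\eta\int_{rD'_\chi}\eta=\int_{rD_\chi}\eta\int_{D'_\chi}\eta.
\end{equation}
Now $\eta$ is a linear combination of pull-backs, under homomorphisms $J\to A_g$, of the $g$-eigendifferential of $A_g$. Let $\log$ be the logarithm attached to that differential. By~\eqref{eqn:DD}, the $g$-parts of all the images of $D_\chi$ and $D'_\chi$ lie in one space $\mathcal M$. If those of $D'_\chi$ all vanish, both sides of~\eqref{eqn:det} are zero. Otherwise $\mathcal M$ is spanned by a single element $P$, by Theorem~\ref{thm:kol}. The pair of integrals over $D_\chi,rD_\chi$ and the pair over $D'_\chi,rD'_\chi$ are then both multiples of $(\log P,\log rP)$. This proves~\eqref{eqn:wedge}.

\medskip

We now compute the two sides of~\eqref{eqn:wedge} to first order. Let $H_n\in\Z[T]$ be the complete symmetric polynomial of degree $n$ in $t$ and $\vartheta t$, with $H_{-1}=0$. By~\eqref{eqn:T}, $dS_n/dT=n(H_{n-1}-3H_{n-2})$. Hence $I'\in R[[T]]$, and $I'(T_\pm)\equiv c_1+c_2\bmod2$. We have
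\[ \int_D\Omega=I(T(Q))+I(T(Q'))-2I(T_+). \]
If the sign in~\eqref{eqn:close} is $+$, this equals
\[ -3(\lambda+\lambda')\bigl((2+\sqrt3)I'(T_+)+O(2)\bigr), \]
since the terms of higher order are $O(\lambda^2/2)$. If the sign is $-$, it equals
\[ 2\bigl(I(T_-)-I(T_+)\bigr)+O(16)=-24\bigl(\sqrt3\,I'(T_+)+O(2)\bigr). \]
In both cases, after dividing $A_0$ and $A_1$ by the same power of $2$, we get
\begin{equation}\label{eqn:A}
A_0\equiv0,\qquad A_1\equiv c_1+c_2\pmod{2R}.
\end{equation}

Next, $\int_{D'}\Omega=I(T(Q_1))-I(T_+)$. Here $I(T_+)=2\sum c_nt(Q_0)^n/n$ is $O(2)$, as $\ord t(Q_0)=1/2$. At $Q_1$, both $T$ and $N=3T+18$ are uniformisers of $\Z_2[\sqrt3]$. Modulo $2$ we thus have $T\equiv N\equiv1+\sqrt3$ and $T^2/2\equiv N^2/2\equiv\sqrt3$. The relation $S_{2n}=S_n^2-2N^n$ now gives
\[ S_1\equiv\frac{S_4}4\equiv1+\sqrt3,\qquad\frac{S_2}2\equiv\frac{S_8}8\equiv1\pmod2, \]
and $S_{2^e}/2^e\equiv0$ for $e\ge4$. For odd $m\ge3$, the quotient $S_{2^em}/S_{2^e}$ has valuation at least $2^{e-1}$, because $\ord t(Q_1)=1/4$. So all the other $S_n/n$ are $O(2)$ as well. Therefore $B_0,B_1\in R$, and
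\begin{equation}\label{eqn:B}
B_0\equiv c_1+c_2+c_4+c_8\pmod{2R}.
\end{equation}

These coefficients are linked by the Eichler--Shimura congruence. Let $\Fr$ be the Frobenius morphism of the special fibre. Then the trace map $\Fr_*$ acts on $\Lambda/\fl\Lambda$ as $a_2=a_2(g)$. The morphism $\Phi=\iota^{-1}\Fr$ fixes $s$. By~\eqref{eqn:Theta}, $t\circ\Phi^e$ is a power series in $t^{2^e}$ with leading term $t^{2^e}$. Hence for every $\eta\in\Lambda$,
\begin{equation}\label{eqn:cartier}
c_{2^e}(\eta)\equiv c_1(\Phi^e_*\eta)\equiv a_2^e\,c_1\bigl((\iota^e)^*\eta\bigr)\pmod\fl.
\end{equation}
Also $c_1(\vartheta^*\eta)\equiv c_1(\eta)$. So $c_{2^e}\equiv\alpha^ec_1\bmod\fl R$, where $\alpha=a_2[\iota]$. Combining \eqref{eqn:wedge}, \eqref{eqn:A} and~\eqref{eqn:B}, we find that
\[ 0\equiv(1+\alpha)(1+\alpha+\alpha^2+\alpha^3)\,c_1^2\equiv(1+a_2)^4c_1^2\pmod{\fl R}. \]
By Lemma~\ref{lem:g}, $c_1^2\equiv0\bmod \fl R$. The only involution of $\overline C$ is $\iota$, so the coefficient of the identity in $c_1^2$ is congruent to $(c_1(\eta)+c_1(\iota^*\eta))^2$. To reach a contradiction, it remains to find $\eta\in\Lambda$ with $c_1(\eta)\not\equiv c_1(\iota^*\eta)\bmod\fl$.

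First, the functional $\eta\mapsto c_1(\eta)$ is non-zero on $\Lambda/\fl\Lambda$. Otherwise $\eta\mapsto c_2(\eta)$ vanishes too, by~\eqref{eqn:cartier}. As $\Lambda$ is $G$-stable, every differential in $\Lambda/\fl\Lambda$ then has a double zero at each supersingular point. But a component of $X$ has $\#G/24$ such points, while its canonical degree is
\[ \frac{\#G}2\Bigl(\frac16-\frac1p\Bigr)<\frac{\#G}{12}. \]
Second, $A_4$ acts on this functional through a character of order $3$. Conjugation by $\iota\in S_4\setminus A_4$ inverts that character. So the functionals $c_1(\eta)$ and $c_1(\iota^*\eta)$ are different, and the required $\eta$ exists.

\begin{prop}\label{prop:4}
For $n=p\ge11$ as in~\eqref{eqn:p}, every primitive solution of~\eqref{eqn:main} is trivial.
\end{prop}

\section{Case 5}

Lemma~\ref{lem:g} fails for $p=7$. Instead we follow Darmon and Merel~\cite{DM} and use the point of order $2$ on $E$. The quotient of $X$ by the normaliser of $C$ is $X_{\mathrm{ns}}^+(7)$, which has genus $0$ and degree $21$ over the $j$-line. Let $Z$ be the normalisation of its fibre product with $X_0(2)$. The Jacobian of $Z$ is isogenous to a product of abelian varieties attached to newforms of level dividing $98$. These all have analytic rank $0$, so the Jacobian has finitely many rational points~\cite{KL}.

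The points $Q$ and $Q_0$, together with the subgroups generated by $(0,0)$, define $P\in Z(k)$ and $P_0\in Z(\Q)$. The conjugate $P'$ of $P$ comes from $Q'$. The class of $P+P'-2P_0$ is torsion, so every regular differential has integral zero over~it.

The function $h=64(\lambda-1)$ is a coordinate on $X_0(2)$, with $j=(h+16)^3/h$. The image of our residue disc in $X_{\mathrm{ns}}^+(7)$ is its quotient by $V$, and has parameter $\gamma$. On its preimage in $Z$, put $m=(h+16)/\gamma$. Then $h=m^3$ and $\gamma=m^2+16/m$, so this preimage is the annulus $0<\ord m<4$. By~\eqref{eqn:gamma},
\[ m(P_0)=-4,\quad m(P)=-4(1-\lambda)^{1/3},\quad m(P')=-4(1-\lambda')^{1/3}. \]

The reduction of $Z$ at $2$ consists of two lines crossing at the supersingular points~\cite{DR}. There are at least two crossings, because the $j$-map has local degree at most $12$ at a supersingular point. So the dualising sheaf has a section with unit residue on our annulus. It has the form
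\[ \Bigl(b_0+\sum_{n\ge1}\bigl(b_nm^n+b_{-n}(16/m)^n\bigr)\Bigr)\frac{dm}m, \]
with all $b_n\in W$ and $b_0\in W^\times$. The three points lie in a disc inside the annulus, so we may integrate term by term. The integral over $P+P'-2P_0$ is
\[ \tfrac13b_0\log\bigl((1-\lambda)(1-\lambda')\bigr)+O(4\lambda)=-\tfrac13b_0(\lambda+\lambda')+O(4\lambda). \]
This is non-zero, since $\ord(\lambda+\lambda')=\ord\lambda+1$.

\begin{prop}\label{prop:5}
For $n=7$, every primitive solution of~\eqref{eqn:main} is trivial.
\end{prop}

Propositions~\ref{prop:4} and~\ref{prop:5} cover all the primes in~\eqref{eqn:p}, and Theorem~\ref{thm:main} follows.

\begin{thebibliography}{99}

\bibitem{AS} S. Anni and S. Siksek, \emph{Modular elliptic curves over real abelian fields and the generalized Fermat equation $x^{2\ell}+y^{2m}=z^p$}, Algebra Number Theory \textbf{10} (2016).

\bibitem{As} V. Asiryan, \emph{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510.

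\bibitem{BC} M. A. Bennett and I. Chen, \emph{Multi-Frey $\Q$-curves and the Diophantine equation $a^2+b^6=c^n$}, Algebra Number Theory \textbf{6} (2012).

\bibitem{BCDY} M. A. Bennett, I. Chen, S. R. Dahmen and S. Yazdani, \emph{Generalized Fermat equations: a miscellany}, Int. J. Number Theory \textbf{11} (2015).

\bibitem{BEN} M. A. Bennett, J. S. Ellenberg and N. C. Ng, \emph{The Diophantine equation $A^4+2^\delta B^2=C^n$}, Int. J. Number Theory \textbf{6} (2010).

\bibitem{BS} M. A. Bennett and C. M. Skinner, \emph{Ternary Diophantine equations via Galois representations and modular forms}, Canad. J. Math. \textbf{56} (2004).

\bibitem{BD} M. Bertolini and H. Darmon, \emph{Kolyvagin's descent and Mordell--Weil groups over ring class fields}, J. reine angew. Math. \textbf{412} (1990).

\bibitem{Br} N. Bruin, \emph{Chabauty methods using elliptic curves}, J. reine angew. Math. \textbf{562} (2003).

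\bibitem{BH} C. J. Bushnell and G. Henniart, \emph{The local Langlands conjecture for $\GL(2)$}, Springer, 2006.

\bibitem{Chen} I. Chen, \emph{On the equation $a^2+b^{2p}=c^5$}, Acta Arith. \textbf{143} (2010).

\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995).

\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's Last Theorem}, J. reine angew. Math. \textbf{490} (1997).

\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, in Lecture Notes in Math. \textbf{349}, Springer, 1973.

\bibitem{Edi} B. Edixhoven, \emph{The weight in Serre's conjectures on modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem{El} J. S. Ellenberg, \emph{Galois representations attached to $\Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$}, Amer. J. Math. \textbf{126} (2004).

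\bibitem{FLS} N. Freitas, B. V. Le Hung and S. Siksek, \emph{Elliptic curves over real quadratic fields are modular}, Invent. Math. \textbf{201} (2015).

\bibitem{FNS} N. Freitas, B. Naskr\c{e}cki and M. Stoll, \emph{The generalized Fermat equation with exponents $2,3,n$}, Compos. Math. \textbf{156} (2020).

\bibitem{FS} N. Freitas and S. Siksek, \emph{The asymptotic Fermat's Last Theorem for five-sixths of real quadratic fields}, Compos. Math. \textbf{151} (2015).

\bibitem{He} G. Henniart, \emph{Sur l'unicit\'e des types pour $\GL_2$}, appendix to a paper of C. Breuil and A. M\'ezard, Duke Math. J. \textbf{115} (2002).

\bibitem{Ka} S. Kamienny, \emph{Torsion points on elliptic curves and $q$-coefficients of modular forms}, Invent. Math. \textbf{109} (1992).

\bibitem{KL} V. A. Kolyvagin and D. Yu. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. \textbf{1} (1990).

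\bibitem{LMFDB} The LMFDB Collaboration, \emph{The $L$-functions and modular forms database}, \texttt{www.lmfdb.org}.

\bibitem{Ne} J. Nekov\'a\v{r}, \emph{The Euler system method for CM points on Shimura curves}, in London Math. Soc. Lecture Note Ser. \textbf{320}, Cambridge University Press, 2007.

\bibitem{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, 11 December 2026.

\bibitem{Po} B. Poonen, \emph{Some Diophantine equations of the form $x^n+y^n=z^m$}, Acta Arith. \textbf{86} (1998).

\bibitem{PS} B. Poonen and M. Stoll, \emph{Most odd degree hyperelliptic curves have only one rational point}, Ann. of Math. \textbf{180} (2014).

\bibitem{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. \textbf{88} (1968).

\bibitem{Si} S. Siksek, \emph{Chabauty for symmetric powers of curves}, Algebra Number Theory \textbf{3} (2009).

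\bibitem{SS} S. Siksek and M. Stoll, \emph{The generalised Fermat equation $x^2+y^3=z^{15}$}, Arch. Math. \textbf{102} (2014).

\bibitem{Tu} J. B. Tunnell, \emph{On the local Langlands conjecture for $\GL(2)$}, Invent. Math. \textbf{46} (1978).

\end{thebibliography}

\end{document}
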